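# Smooth Pseudo-Rotations of the Disc with Arbitrary Pure Point Spectrum

Claude

*Autonomous unpublished manuscript*

We construct a dense set of Liouville angles $\alpha$ with the following property. Every ergodic transformation with pure point spectrum on a non-atomic space is metrically isomorphic to a $C^\infty$ area-preserving pseudo-rotation of the closed disc of angle $\alpha$. The same holds on the annulus and on the sphere. In particular, Diophantine circle rotations and odometers have smooth models on these surfaces, and a single $\alpha$ forms a non-standard couple of angles with every irrational $\beta$. The proof is an approximation by conjugation in which the conjugacies are much larger than the usual convergence condition allows.

## 1. Introduction

An irrational pseudo-rotation of the annulus turns all its orbits at the same asymptotic speed $\alpha$. Béguin, Crovisier, Le Roux and Patou [BCLP] asked how much such a map must resemble the rigid rotation $S_\alpha$. We study this question from the metric side. Following Benhenda [Be1], we call $(\alpha,\beta)$ a *non-standard couple of angles* if some smooth area-preserving pseudo-rotation of angle $\alpha$ is metrically isomorphic to the circle rotation $R_\beta$.

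Anosov and Katok [AK] found the first couples $(\alpha,\alpha)$. Fayad, Saprykina and Windsor [FSW] obtained $(\alpha,\alpha)$ for every Liouville $\alpha$. Benhenda realized torus translations with one prescribed Liouville coordinate [Be2], and a dense set of couples with $\alpha$ and $\beta$ rationally independent [Be1]. By Herman's last geometric theorem [FKr], $\alpha$ must be Liouville. Whether $\beta$ can be Diophantine is left open in [Be1]. Fayad and Katok [FKa, §7] ask for a non-standard smooth realization of a Diophantine rotation on any manifold, and also for a smooth realization of an odometer. Zero entropy alone does not guarantee a smooth model [OA].

The usual form of the Anosov–Katok method cannot give a Diophantine $\beta$. It produces iterates $T^{q_n}$ that approach the identity faster than any power of $1/q_n$, and this excludes Diophantine eigenvalues (see §1.4). We remove this limitation.

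Let $M$ be a compact connected surface with an effective smooth circle action $S_t$ preserving a smooth probability area $\mu$. Let $\bar{\mathcal A}_\alpha$ be the $C^\infty$ closure of the set of smooth area-preserving conjugates of $S_\alpha$.

**Theorem 1.1.** *There is a dense set $\mathcal L$ of Liouville numbers with the following property. Let $\alpha\in\mathcal L$, let $M$ be as above, and let $U$ be an ergodic automorphism with pure point spectrum of a non-atomic Lebesgue space. Then some $T\in\bar{\mathcal A}_\alpha$ is metrically isomorphic to $U$ and has the same infinite jet as $S_\alpha$ along $\partial M$. If $M$ is the disc, the annulus or the sphere, then $T$ is a pseudo-rotation of angle $\alpha$.*

**Corollary 1.2.** *If $\alpha\in\mathcal L$, then $(\alpha,\beta)$ is a non-standard couple of angles for every irrational $\beta$. Every irrational circle rotation and every odometer is isomorphic to a $C^\infty$ area-preserving diffeomorphism of the disc.*

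We do not determine all the admissible angles $\alpha$. However, they must form a small set.

**Proposition 1.3.** *Let $\beta$ be Diophantine. The angles of the smooth area-preserving pseudo-rotations of the disc that are isomorphic to $R_\beta$ form a dense set which is meagre and has measure zero.*

### 1.1. Definitions

We write $\mathbb T=\mathbb R/\mathbb Z$, $\|\cdot\|$ for the distance to $\mathbb Z$, $\mathbb A=\mathbb T\times[0,1]$, $S_t(x,y)=(x+t,y)$ and $Q=[0,1]^2$. We work on $\mathbb A$ until §3.6.

Let $d_r$ be the $C^r$ distance. For a diffeomorphism $F$, let $L_r(F)$ be the logarithm of the larger of the norms of the two operators $u\mapsto u\circ F^{\pm1}$ on $C^r$. Then $L_r(FF')\le L_r(F)+L_r(F')$. By the Faà di Bruno formula, $e^{L_r(F)}$ and the $C^r$ norm of $F^{\pm1}$ are polynomially bounded in terms of each other, and
$$d_r(HPH^{-1},\mathrm{id})\le C_r\,e^{C_rL_{r+1}(H)}\,d_r(P,\mathrm{id})\qquad\text{if } d_r(P,\mathrm{id})\le1.\tag{1}$$

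Cut $Q$ into rectangles of width $\frac1{4R}$ and height $\frac1R$. A *grid map of order $R$* is a bijection (mod 0) of $Q$ of one of the following two kinds, or the inverse of such a map:

- it permutes these rectangles by translations;
- it sends them affinely, with linear part $\mathrm{diag}(4,\frac14)$, onto the rectangles of the grid of width $\frac1R$ and height $\frac1{4R}$.

### 1.2. Construction of the limit angle $\alpha$

Fix a reduced fraction $p_1/q_1$ and a power of two $k_1\geq2$. Put
$$k_{n+1}=k_n^{\,n+1},\qquad a_n=4^{k_n}.$$
Define $p_{n+1},q_{n+1}$ by
$$p_{n+1}q_n-p_nq_{n+1}=1,\qquad a_nq_n\le q_{n+1}<(a_n+1)q_n .$$
Then $\alpha_n=p_n/q_n$ satisfies $\alpha_{n+1}=\alpha_n+\varepsilon_n$, where $\varepsilon_n=1/(q_nq_{n+1})$. The limit $\alpha$ satisfies $0<\alpha-\alpha_n\le2/a_n$. Since $\log q_n=O(k_{n-1})$, it is Liouville. We let $\mathcal L$ be the set of these limits. It is dense, because $p_1/q_1$ is arbitrary and $k_1$ can be large.

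From now on $\alpha$ is fixed. The symbols $O$ and $o$ refer to $n\to\infty$, and they may depend on an order of differentiation $r$. We often use that
$$q_n,\ k_{n+3}=a_n^{o(1)},\qquad k_n^{O(\sqrt n)}=k_{n+1}^{o(1)}.$$

Let $x_1=0$ and $x_{n+1}=x_n+a_n/(2q_{n+1})$. For $j\in\mathbb Z/q_n\mathbb Z$, define $\kappa^n_j:Q\to\mathbb A$ by
$$\kappa^n_j(t,y)=\big(x_n+j\alpha_n+ta_n/q_{n+1},\ y\big).$$
The strips $\kappa^n_j(Q)$ are the *levels of the $n$-th tower*. They have disjoint interiors and total area at least $1-1/a_n$.

For $0\le i<a_n$, let $J_n(i)\in[0,q_{n+1})$ be the residue of $(i-a_n/2)q_n$ modulo $q_{n+1}$. The numbers $J_n(i)+j$, with $0\le j<q_n$, are distinct. They make up all but fewer than $q_n$ of the integers in $[0,q_{n+1})$. Put $\rho_n=a_{n+1}q_{n+1}/q_{n+2}\in(\frac12,1]$. Since $q_n\alpha_{n+1}=1/q_{n+1}$ mod 1, we have
$$\kappa^{n+1}_{J_n(i)+j}(u,y)=S_{j\varepsilon_n}\,\kappa^n_j\Big(\frac{i+\rho_nu}{a_n},\,y\Big).\tag{2}$$

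### 1.3. Basic steps of the proof

A *program* is a sequence $(\Phi_n,s_n)_{n\ge n_0}$ in which:

- $\Phi_n$ is a composition of at most $4k_n$ grid maps of some order $R_n\le k_n^{8\sqrt n}$;
- $s_n:[0,1]\to\{0,\dots,q_n-1\}$ is a step function with at most $R_{n+1}$ steps.

The next proposition says that every program can be carried out smoothly.

**Proposition 1.4.** *If $n_0$ is large enough, then for every program there are smooth area-preserving diffeomorphisms $H_n,T_n$ of $\mathbb A$, $n\ge n_0$, with the following properties.*

1. *The sequence $T_n$ converges in $C^\infty$ to a pseudo-rotation $T\in\bar{\mathcal A}_\alpha$ of angle $\alpha$, with the same infinite jet as $S_\alpha$ along $\partial\mathbb A$.*
2. *The Lipschitz constant of $H_n$ is $a_n^{o(1)}$.*
3. *$T_nH_n\kappa^n_j=H_n\kappa^n_{j+1}$ for all but $o(q_n)$ values of $j$.*
4. *Outside a set of area $O(1/k_n)$, a point $w=\kappa^{n+1}_J(u,y)$ with $0\le J<q_{n+1}$ satisfies $J+s_n(y)=J_n(i)+j$ for some $0\le i<a_n$ and $0\le j<q_n$, and*
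$$H_{n+1}(w)=H_n\kappa^n_j\big(\Phi_n(t,y)\big),\qquad t=\frac{i+\rho_nu}{a_n}.$$
5. *If $s_n=0$, then $H_n^{-1}H_{n+1}$ preserves each level of the $n$-th tower and is the identity outside these levels.*

In Section 2 we write a program whose limit $T$ is isomorphic to $U$. It reads the $k_n$ base-4 digits of $i$ and uses them to correct the phases of the eigenfunctions. This takes derivatives of size at least $a_n$, whereas the usual method only admits conjugacies of size $a_n^{o(1)}$.

In Section 3 we prove Proposition 1.4. The large conjugacy is the same on almost all levels of the tower, so it costs nothing there. It is switched on and off by a short sequence of simple maps, each supported in a single level. These maps are not small, but they are products of shears with very small Hamiltonians. We move each shear along the *previous* tower, to a level where the previous large conjugacy makes it $C^\infty$-small. Thus each stage prepares the amplification needed by the next one.

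Several ingredients have earlier sources. The general scheme, and the twisting of one tower relative to the preceding one, come from [AK, FSW, Be1]. Permuting cells by sliding rows and columns is as in [BK], and computing with baker's maps is as in [Mo]. Saddle passages amplify perturbations in [GTS, BT1], and shears generate Hamiltonian maps in [BT2]. Producing large maps from few conjugated small ones is the theme of [CF]. Conjugacies spread along towers also appear in the non-rigid $C^1$ pseudo-rotations of [LWY].

### 1.4. Why not every Liouville angle?

*Proof of Proposition 1.3.* Density follows from Theorem 1.1, and measure zero follows from [FKr].

Let $T$ be a pseudo-rotation of the disc of angle $\alpha$, and let $u$ be a unit eigenfunction with eigenvalue $e^{2\pi i\beta}$. There is $\delta>0$ such that $\|u\circ F-u\|_{L^2}<1$ whenever $F$ preserves area and $d_0(F,\mathrm{id})\le\delta$. Since $d_0(T^{mq},\mathrm{id})\le m\,d_0(T^q,\mathrm{id})$, we get $\|mq\beta\|<\frac16$ for all $1\le m\le\delta/d_0(T^q,\mathrm{id})$. Hence
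$$\|q\beta\|\le d_0(T^q,\mathrm{id})/\delta .$$

By [AFLXZ, Lemma 3.1 and its corollary], an area-preserving pseudo-rotation of the disc of angle $\theta$ moves points by at most $C\|\theta\|^{1/2}$ times its Lipschitz constant. Applying this to $T^q$ gives $\|q\beta\|\le C^q\|q\alpha\|^{1/2}$. If $\beta$ is Diophantine, then $\liminf_q\frac1q\log\|q\alpha\|>-\infty$, and this condition defines a meagre set. ∎

## 2. The metric isomorphism

In this section we assume Proposition 1.4 and prove Theorem 1.1 on $\mathbb A$.

By the Halmos–von Neumann theorem, $U$ is the translation by an element $g$ of an infinite compact metrizable abelian group $G$, and $g$ generates a dense subgroup. We denote Haar measure by $|\cdot|$ and view characters as maps $G\to\mathbb T$. The map $\chi\mapsto\chi(g)$ is injective. Its image is an infinite subgroup of $\mathbb T$, so it is dense. We fix an enumeration of the characters.

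For a finite set $F$ of characters, put $d_F(\gamma,\gamma')=\max_{\chi\in F}\|\chi(\gamma-\gamma')\|$, with $d_\emptyset=0$. An *$F$-set* is the preimage of a Borel set under the natural map $G\to\mathbb T^F$.

### 2.1. Coding the group, and the functions $s_n$

For $n\ge n_0$ we define:

- an increasing sequence of sets $F_n$ of at most $\sqrt n$ characters;
- an ordered finite partition $\mathcal E_n$ of $G$ into $F_n$-sets of $d_{F_n}$-diameter at most $k_n^{-2}$;
- a measure isomorphism $\psi_n:[0,1]\to G$ that runs through the elements of $\mathcal E_n$ in order, so that each $\psi_n^{-1}(E)$ is an interval.

We start with $F_{n_0}=\emptyset$ and $\mathcal E_{n_0}=\{G\}$.

The stages are grouped into consecutive *cycles*. Suppose that a cycle begins at stage $e$. Choose compact $F_e$-sets $K_E\subset E$, for $E\in\mathcal E_e$, of total measure at least $1-1/k_e$. Let $\delta_e>0$ be a lower bound for their mutual $d_{F_e}$-distances. Choose a *marking stage* $m\ge e$, and then a *twisting stage* $l\ge m+2$, such that
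$$\delta_ek_m\ge k_e,\qquad k_l\ge k_mq_{m+1},\qquad l\ge(\#F_e+2)^2.\tag{3}$$
The next cycle begins at stage $l+1$.

**The stages $e\le n<l$.** Put $F_{n+1}=F_n$ and $s_n=0$. Cut each element of $\mathcal E_n$ along the preimages of the cubes of side $k_{n+1}^{-2}$ in $\mathbb T^{F_{n+1}}$. The pieces, ordered lexicographically, form $\mathcal E_{n+1}$. Thus $\psi_{n+1}^{-1}(E)=\psi_n^{-1}(E)$ for $E\in\mathcal E_n$.

**The stage $l$.** For $0\le v<k_l$, let $I_v=[v/k_l,(v+1)/k_l)$, and choose an integer $0\le s(v)<q_l$ with
$$\|x_{l+1}+s(v)\alpha_{l+1}-v/k_l\|\le2/q_l .$$
For a character $\chi$, the sets
$$E_v=(E+s(v)g)\cap\chi^{-1}(I_v),\qquad E\in\mathcal E_l,\quad 0\le v<k_l,$$
partition $G$.

Let $\chi$ run through a sequence of distinct characters. For each integer $j\ne0$, the character $j\chi$ leaves every finite set, because multiplication by $j$ is finite-to-one on $\mathbb T$. By the Riemann–Lebesgue lemma, $|E_v|\to|E|/k_l$. We can therefore fix $\chi$ such that
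$$\|\chi(g)-\alpha_{l+1}\|\le q_{l+1}^{-2},\qquad \sum_E\Big|\,|E|-\sum_v|E_v|\,\Big|\le\frac1{k_l\,\#\mathcal E_l}.\tag{4}$$

To form $F_{l+1}$, add to $F_l$ both $\chi$ and the first character of the enumeration that is not in $F_l$. To form $\mathcal E_{l+1}$, cut the sets $E_v$ along cubes as before, and order the pieces lexicographically by $(E,v,\text{cube})$. Put $s_l(y)=s(v)$ when $\psi_{l+1}(y)\in E_v$.

By (4), outside a set of measure $1/k_l$, the points $\psi_l(y)$ and $\psi_{l+1}(y)-s_l(y)g$ lie in the same element of $\mathcal E_l$. So at every stage
$$\int_0^1d_{F_n}\big(\psi_{n+1}(y),\ \psi_n(y)+s_n(y)g\big)\,dy\le 2/k_n.\tag{5}$$
Moreover $\bigcup_n F_n$ contains all characters. Since $\#\mathcal E_{n+1}\le k_n\,k_{n+1}^{2\sqrt{n+1}}\,\#\mathcal E_n$, the integer $R_n=k_n^2\,\#\mathcal E_n$ is at most $k_n^{8\sqrt n}$.

### 2.2. The maps $\Phi_n$

Fix $n$, and write $k=k_n$ and $R=R_n$. We call the intervals $[r/R,(r+1)/R)$ *bands*.

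**Lemma 2.1.** *For every $\gamma\in G$ there is a permutation $\pi$ of the bands, acting by translations, such that*
$$\int_0^1d_{F_n}\big(\psi_n(\pi y),\ \psi_n(y)+\gamma\big)\,dy\le4/k^2.$$

*Proof.* The matrix $R\,|(\psi_n(I)+\gamma)\cap\psi_n(I')|$, indexed by pairs of bands, is doubly stochastic. By Birkhoff's theorem there is a permutation $\pi$ for which all the entries $(I,\pi I)$ are positive.

All but $\#\mathcal E_n$ bands are mapped by $\psi_n$ into a single element of $\mathcal E_n$. If $I$ and $\pi I$ both have this property, the integrand is at most $2/k^2$ on $I$. The other bands have total length at most $2\#\mathcal E_n/R=2/k^2$. ∎

Write $i=\sum_{p=1}^ki_p4^{k-p}$ in base 4. The condition $i<a_n/2$ depends only on $i_1$. Therefore $J_n(i)=\sum_pJ_{n,p}(i_p)$ for some integer-valued functions $J_{n,p}$. Let $\pi_{p,d}$ be the permutation given by Lemma 2.1 for $\gamma=J_{n,p}(d)g$, and put
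$$\Pi_p(t,y)=(t,\ \pi_{p,\lfloor4t\rfloor}\,y).$$

Consider a partition of $[0,1]$ into intervals with endpoints in $\mathbb Z/R$. Its *baker's map* is defined, for $y$ in the interval $[y_0,y_1)$, by
$$(t,y)\mapsto\Big(4t-d,\ y_0+\frac{d(y_1-y_0)+y-y_0}4\Big),\qquad d=\lfloor4t\rfloor.$$
These maps and the $\Pi_p$ are grid maps of order $R$. Let $\Omega$ be the baker's map of the partition into bands, and put
$$\Phi_n^*=\Omega^{-k}(\Omega\Pi_k)\cdots(\Omega\Pi_1).$$

The map $\Omega$ shifts the digits of $t$ and commutes with permutations of the bands. So, with $i=\lfloor a_nt\rfloor$,
$$\Phi_n^*(t,y)=(t,y^*),\qquad y^*=\pi_{k,i_k}\cdots\pi_{1,i_1}\,y.$$
The permutations preserve length and $d_{F_n}$ is translation invariant. Hence, for each $i$,
$$\int_0^1d_{F_n}\big(\psi_n(y^*),\ \psi_n(y)+J_n(i)g\big)\,dy\le4/k_n.\tag{6}$$

We take $\Phi_n=\Phi_n^*$, except at the marking stage $m$ of a cycle. There we round down to multiples of $1/R_m$ the endpoints of the intervals $\psi_m^{-1}(E)$, $E\in\mathcal E_e$. This gives intervals $\hat I_E$. If $\hat\Omega$ is their baker's map, we take
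$$\Phi_m=\hat\Omega^{k_m/2}\,\Phi_m^* .$$

The sequence $(\Phi_n,s_n)$ is a program. Let $H_n,T_n,T$ be given by Proposition 1.4.

### 2.3. The factor map

Define $f_n:\mathbb A\to G$ by
$$f_n\big(H_n\kappa^n_j(t,y)\big)=\psi_n(y)+jg,\qquad0\le j<q_n,$$
and by $f_n=0$ elsewhere.

**Lemma 2.2.** *The maps $f_n$ converge almost everywhere to a map $f$ such that $f\circ T=f+g$. In each cycle,*
$$\int d_{F_n}(f,f_n)\,d\mu=O(1/k_n)\qquad\text{for } m<n\le l+1.\tag{7}$$

*Proof.* Let $z=H_{n+1}(w)$, with $w$ as in property 4. The distribution of $(t,y)$ on $Q$ has density at most 2. We have $f_{n+1}(z)=\psi_{n+1}(y)+Jg$ and $J+s_n(y)=J_n(i)+j$. So (5) and (6) give, on integrating over these points $z$,
$$\int d_{F_n}\big(f_{n+1}(z),\ \psi_n(y^*)+jg\big)\,d\mu(z)=O(1/k_n).\tag{8}$$

On the other hand, $f_n(z)=\psi_n(y^\circ)+jg$, where $y^\circ$ is the second coordinate of $\Phi_n(t,y)$. If $n$ is not a marking stage, then $y^\circ=y^*$. If $n=m$, then $y^\circ$ and $y^*$ lie in the same interval $\hat I_E$. In that case, outside a set of area $O(k_m^{-2})$, both $\psi_m(y^\circ)$ and $\psi_m(y^*)$ lie in $E$, whose diameter for $d_{F_m}=d_{F_e}$ is at most $k_e^{-2}$.

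Thus $\int d_{F_n}(f_{n+1},f_n)\,d\mu=O(1/k_n)$, with an additional term $k_e^{-2}$ at marking stages. These bounds are summable. So $\chi\circ f_n$ converges almost everywhere for every character $\chi$. This proves the convergence of $f_n$, and summing the bounds gives (7).

By property 3, $f_n\circ T_n=f_n+g$ outside a set of area $o(1)$. The $T_n$ preserve area and converge uniformly, so $f_n\circ T_n\to f\circ T$ in measure. Hence $f\circ T=f+g$. ∎

### 2.4. Generation

**Lemma 2.3.** *There is a sequence of measurable maps $\Xi:G\to\mathbb A$, one for each cycle, such that $\Xi\circ f\to\mathrm{id}$ in measure.*

*Proof.* Consider a cycle $(e,m,l)$, with its character $\chi$. We say that a statement holds *for most $z$* if it fails on a set whose area tends to $0$ as $e\to\infty$. Write $z=H_{m+1}\kappa^{m+1}_J(u,y)$, and use the notation of property 4 at stage $m$.

*First, $f(z)$ determines $J$ for most $z$.* Let $\xi_n(z)\in\mathbb T$ be the first coordinate of $H_n^{-1}z$. Property 5 applies at the stages $m+1,\dots,l-1$. It shows that $\xi_{m+2}(z)$ lies in the projection of the level $J$, and that $\|\xi_l-\xi_{m+2}\|\le2/q_{m+2}$.

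Now write $z=H_{l+1}\kappa^{l+1}_{J'}(u',y')$. By property 4 at stage $l$, by (2), and by the choices of $s(v)$ and $\chi$, we have outside a set of area $O(1/k_l)$
$$\begin{aligned}\xi_l(z)&=x_{l+1}+\big(J'+s_l(y')\big)\alpha_{l+1}+O(1/q_l)\\&=\chi(\psi_{l+1}(y'))+J'\chi(g)+O(1/k_l)\\&=\chi(f_{l+1}(z))+O(1/k_l).\end{aligned}$$
Together with (7) and (3), this gives
$$\int\|\chi\circ f-\xi_{m+2}\|\,d\mu=O\Big(\frac1{k_l}+\frac1{q_{m+2}}\Big)=o\Big(\frac1{q_{m+1}}\Big).$$
The variable $\xi_{m+2}$ is uniformly distributed, and the levels have width at least $1/(2q_{m+1})$. So for most $z$, the point $\chi(f(z))$ lies in the projection of the level $J$. Since $s_m=0$, the index $J$ in turn determines $i$ and $j$.

*Second, for most $z$, $f(z)$ determines the set $E\in\mathcal E_e$ for which $y^*\in\hat I_E$.* For most $z$ we have $\psi_m(y^*)\in K_E$. By (7), (8), (3) and Markov's inequality, for most $z$ the $d_{F_e}$-distance from $f(z)-jg$ to $\psi_m(y^*)$ is less than $\delta_e/3$. Then $K_E$ is the compact set of the family that is nearest to $f(z)-jg$.

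*Finally, $i$, $j$ and $E$ locate $z$.* The first coordinate of $\Phi_m(t,y)=\hat\Omega^{k_m/2}(t,y^*)$ is determined to within $a_m^{-1/2}$ by the last $k_m/2$ digits of $i$. The second is determined to within $a_m^{-1/2}$ by $E$ and the first $k_m/2$ digits of $i$. By properties 2 and 4, most $z$ lie within $a_m^{-1/2+o(1)}$ of a point that depends only on $(i,j,E)$. This defines $\Xi$. ∎

By Lemma 2.3, $f$ is injective on a set of full area. By Lemma 2.2, $f_*\mu$ is invariant under translation by $g$, so it is Haar measure. Therefore $f$ is a metric isomorphism between $T$ and $U$.

## 3. The sequence of conjugacies

We now prove Proposition 1.4. The construction uses finitely many inequalities which hold for all large $n$, uniformly in the program. They determine $n_0$.

### 3.1. Gates

The vertical and horizontal *shears* with *profile* $\varphi$ are
$$V_\varphi(x,y)=(x,y+\varphi(x)),\qquad W_\varphi(x,y)=(x+\varphi(y),y).$$
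A *gate* is a diffeomorphism of $\mathbb R^2$ supported in the interior of $Q$, written as a composition of at most eight shears. We require the profiles to be smooth, supported in $[0,1]$, bounded by 1, and of integral zero.

The inverse of a gate is a gate. Looking at points far from $Q$, we see that the vertical profiles of a gate add up to zero, and so do the horizontal ones.

We first need a saddle from which orbits do not come back too soon.

**Lemma 3.1.** *There are $C,\delta>0$ and, for each $k\ge1$, a composition $\Theta_k$ of eight shears, supported in $[-Ck,Ck]^2$, with the following properties.*

- *The profiles are odd, supported in $[-Ck,Ck]$ and bounded by $Ck$. Their derivatives of each positive order are bounded independently of $k$.*
- *If $U_0=[-\delta,\delta]^2$ and $0\le p\le k$, then*
$$U_0\cap\Theta_k^{-p}U_0=[-4^{-p}\delta,4^{-p}\delta]\times[-\delta,\delta],$$
*and $\Theta_k^p=\mathrm{diag}(4^p,4^{-p})$ on this rectangle.*

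*Proof.* Let $\sigma$ be smooth, odd and nondecreasing, with $\sigma(x)=x$ on $[-1,1]$ and $\sigma=2$ on $[3,\infty)$. Put
$$\Theta_+=W_{-2\,\mathrm{id}}\circ V_{-\sigma\circ(\mathrm{id}+\sigma)^{-1}}\circ W_{\mathrm{id}}\circ V_\sigma .$$
A direct computation shows that:

- $\Theta_+(x,y)=(2x,y/2)$ near the origin;
- $\Theta_+(x,0)=(x+\sigma(x),0)$ for all $x$;
- $\Theta_+(x,y)=(x-y\pm2,y)$ for $\pm x\ge10$ and $|y|\le1$.

Let $\Theta_-$ be the conjugate of $\Theta_+$ by $(x,y)\mapsto(x,-y)$. It is the same word with all profiles negated. Put $\Theta=\Theta_-\Theta_+$. The profiles of each kind in $\Theta$ add up to zero. The map $\Theta$ equals $\mathrm{diag}(4,\frac14)$ on some square $[-\delta_0,\delta_0]^2$. It moves the points of the horizontal axis outwards along that axis. It equals $(x\pm4,y)$ for $\pm x\ge20$ and $|y|\le1$.

The points $(x,0)$ with $\delta_0\le|x|\le4\delta_0$ reach $\{|x|>21\}$ in a bounded number of steps. By continuity, we can choose $\delta<\delta_0/2$ such that the points of
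$$\{\delta_0\le|x|\le4\delta_0,\ |y|\le\delta\}$$
reach $\{|x|\ge20\}$ without leaving $\{|x|>\delta,\ |y|\le1\}$. From then on they are translated outwards. A point of $U_0$ moves linearly until it enters the displayed set. So an orbit that leaves $U_0$ never returns, and $\Theta$ has the second property. Moreover, the first $k$ iterates of $U_0$ lie in $[-C_1k,C_1k]\times[-1,1]$ for some constant $C_1$.

Now multiply every profile by the same even cutoff function, equal to 1 on $[-L,L]$ and supported in $[-2L,2L]$. Here $L=C_2k$, with $C_2$ large. The resulting word $\Theta_k$ agrees with $\Theta$ on the last rectangle. Outside $[-18L,18L]^2$, only shears of one kind act along the word, and they cancel. ∎

**Lemma 3.2.** *Let $\Phi$ be a grid map of order $R$, and let $K\ge1$ be an integer. There is $\ell\ge1/(CRK)$ such that $\Phi$ agrees, outside a set of area $1/K$, with a composition of at most $C\ell^{-6}$ gates. These gates are supported in $[\ell,1-\ell]^2$, and their profiles have $C^r$ norm at most $C_r\ell^{-7r}$.*

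*Proof.* It suffices to treat the two kinds of grid maps, since we can then take inverses. Cut $Q$ into square *cells* of side $\ell=1/(4RC_0K)$, where $C_0$ is a large integer. The eight outermost layers of cells form the *frame*. The other cells are *inner*. We allow discontinuous profiles at first.

*Permutations.* In the plane, slide one column of cells by one cell, and one row by one cell. The commutator of these two shears is a 3-cycle. It involves the cell at the crossing, a horizontal neighbour and a vertical neighbour. All four orientations occur, according to the directions of the slides.

To obtain profiles of integral zero, we also slide the fourth column and the fourth row of $Q$, in the opposite directions. This adds three 3-cycles, all inside the frame. So every L-shaped 3-cycle of inner cells is the action on the inner cells of a commutator of two shears.

Number the inner cells along a path of adjacent cells. A 3-cycle of consecutive cells is a bounded product of L-shaped ones. By sorting, every even permutation of the inner cells is therefore a product of $O(\ell^{-4})$ of our commutators. A grid map of the first kind permutes the cells, and it agrees with an even permutation of the inner cells outside an area $O(\ell)$.

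*Changes of shape.* Let $\Phi$ be of the second kind. Cut $Q$ into *tiles* of width $\ell$ and height $4\ell$. Cut each tile into four vertical strips. The map $\Phi$ sends each strip onto a cell.

Reserve a square block of a bounded number of inner cells. A rescaled copy of $\Theta_1$ is a gate supported in this block which maps a tile linearly, by $\mathrm{diag}(4,\frac14)$, onto a row of four cells. For each tile made of inner cells outside the block, do the following. Bring it into the block by an even permutation, apply this gate, and send the four resulting cells back to the four cells of the tile by another even permutation. These permutations can be chosen to move only cells of the tile and of the block.

After all these tiles have been treated, one more even permutation gives $\Phi$ outside an area $O(\ell)$. We have used $O(\ell^{-6})$ commutators and gates.

*Smoothing.* In each commutator, smooth the profiles within distance $\ell^7$ of their jumps, without enlarging their supports. Do this in the same way for the two columns and for the two rows, so that the integrals remain zero. The commutator is changed on an area $O(\ell^7)$. Its support lies within $2\ell$ of the four crossing cells, so it is now a gate. All the maps preserve area, so the total error is $O(\ell)$. This is at most $1/K$ if $C_0$ is large. ∎

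### 3.2. The large conjugacies $B_n$

At stage $n$ we write $k,a,q,\varepsilon,\rho,\kappa_j$ without the index $n$, and we put
$$b=k_{n+2},\qquad\lambda=b^4,\qquad\eta_n=1/k_{n+1},\qquad Q_n=[\eta_n,1-\eta_n]^2.$$
A diffeomorphism is *moderate* if its $L_r$ is $o(k_n)$ for every $r$. It is *negligible* if its $C^r$ distance to the identity is at most $a_n^{-1+o(1)}$ for every $r$. A bounded product of negligible maps is negligible. By (1), so is the conjugate of a negligible map by a moderate one.

Let $(F_j)$ be a family of diffeomorphisms supported in the interior of $Q$. We denote by $[F_j]$ the diffeomorphism of $\mathbb A$ equal to $\kappa_jF_j\kappa_j^{-1}$ on the level $j$, and to the identity elsewhere. We have
$$L_r([F_j])\le C_r\big(\log q+\max_jL_r(F_j)\big),$$
and $[F_j]$ is negligible if the $F_j$ are uniformly negligible.

**The amplifier.** For $|\nu|\le b$, let $z_\nu=(\frac12+\nu b^{-3},\frac12)$. Center at each $z_\nu$ a copy of $\Theta_k$ rescaled by the factor $100/(\delta\lambda)$. These copies are supported in squares of side $O(kb^{-4})$, which is much less than their spacing.

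Their product $\Lambda$ is a single gate. Indeed, add the vertical profiles of the copies and keep their common horizontal profiles. Along the resulting word a point moves by $O(kb^{-4})$, so it meets the vertical profiles of at most one copy.

Put $A=\Lambda^p$, where $4^p=a/\lambda^2$, and $U_\nu=z_\nu+[-100/\lambda,100/\lambda]^2$. Near $z_\nu$ we use the coordinates $(u,v)$ defined by
$$(t,y)=z_\nu+(\lambda u/a,\ v/\lambda).$$
By Lemma 3.1,
$$U_\nu\cap A^{-1}U_\nu=\{|u|,|v|\le100\},\quad\text{and there}\quad A(t,y)=z_\nu+(u/\lambda,\ \lambda v/a).\tag{9}$$

**The switching.** Apply Lemma 3.2 with $K=k^2$ to each factor of $\Phi_n$. We get a composition $\tilde\Phi_n$ of $k_{n+1}^{o(1)}$ gates that agrees with $\Phi_n$ outside an area $4/k$.

Let $N_n=q_{n-1}a_{n-1}/k_{n+1}^7$. The *switching times* are the integers $\nu N_n$ with $1\le|\nu|\le k_{n+1}$. Their absolute values are at most $q/k_{n+1}^6$. We assign to each of them a gate $O_{n,\nu}$, as follows.

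- For $\nu>0$, in increasing order, the gates spell out $A$ followed by $A^{-1}$, ten times over, and then $\tilde\Phi_n$.
- For $\nu<0$, in increasing order, they spell out $\tilde\Phi_n^{-1}$.
- The gates left over are the identity.

Define $B_{n,j}$, for $j\in\mathbb Z/q\mathbb Z$, by $B_{n,0}=\mathrm{id}$ and
$$B_{n,j}=O_{n,\nu}B_{n,j-1}\ \text{ if }j=\nu N_n\text{ is a switching time},\qquad B_{n,j}=B_{n,j-1}\ \text{ otherwise}.$$
This is consistent modulo $q$. It has the following properties.

- $B_{n,-1}=B_{n,0}=\mathrm{id}$.
- There are $0<j_1<\dots<j_{20}\le q/k_{n+1}^6$ such that $B_{n,j_\iota}=\mathrm{id}$ for odd $\iota$ and $B_{n,j_\iota}=A$ for even $\iota$.
- $B_{n,j}=\tilde\Phi_n$ for all *bulk* indices, that is, for $q/k_{n+1}^6<j<q-q/k_{n+1}^6$.

The gates $O_{n,\nu}$ are supported in $Q_n$, and their profiles have $C^r$ norm at most $C_rk_{n+2}^{Cr}$. Only $k_{n+1}^{o(1)}$ of them are nontrivial. So $B_n=[B_{n,j}]$ satisfies
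$$L_r(B_n)+L_r(A)\le k_{n+1}^{o(1)}.\tag{10}$$
We will take
$$T_n=H_nB_n\,S_{\alpha_n}\,B_n^{-1}H_n^{-1}.$$
Property 3 then holds, because $B_{n,j}$ is constant on the bulk.

### 3.3. Amplification

Transport each gate $O_{n+1,\nu}$ of the *next* stage to the coordinates $(u,v)$ near $z_\nu$, by means of the map $(u,y)\mapsto(\rho u,\ y-\frac12)$. Let $P$ be the product of the resulting diffeomorphisms of $Q$. Their supports are disjoint.

**Lemma 3.3.** *We have $P=P_{20}\cdots P_1$, where each $P_\iota$ is area-preserving and supported in $Q_n$, and $B_{n,j_\iota}P_\iota B_{n,j_\iota}^{-1}$ is negligible.*

*Proof.* Fix $\nu$. In the coordinates $(u,v)$, the factor of $P$ at $z_\nu$ is a word of at most eight shears. Their profiles are supported in $[-1,1]$, are bounded by 1, have integral zero, and have $C^r$ norm $a^{o(1)}$.

For such a profile $\varphi$, let $\bar\varphi$ be its primitive supported in $[-1,1]$. Let $\zeta$ be a cutoff function equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Put $(t',y')=\lambda\big((t,y)-z_\nu\big)$, and consider the Hamiltonians
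$$a^{-1}\bar\varphi(y')\,\zeta(t')\qquad\text{and}\qquad-a^{-1}\bar\varphi(t')\,\zeta(y').$$
We use the convention $\dot t=\partial_yK$, $\dot y=-\partial_tK$ for a Hamiltonian $K$. Both time-one maps are negligible. Let $\tilde W_\varphi$ be the first of them. Define $\tilde V_\varphi$ by requiring that $A\tilde V_\varphi A^{-1}$ be the second.

By (9), in the coordinates $(u,v)$, the maps $\tilde W_\varphi$ and $\tilde V_\varphi$ agree with $W_\varphi$ and $V_\varphi$ on $[-99,99]^2$. They are supported respectively in
$$\mathcal W=U_\nu\cap\{|y'|\le1\}\qquad\text{and}\qquad\mathcal V=A^{-1}\big(U_\nu\cap\{|t'|\le1\}\big).$$
Again by (9), $\mathcal V\cap\mathcal W=[-1,1]^2$.

In the word, replace each shear by the corresponding map $\tilde W_\varphi$ or $\tilde V_\varphi$. Then append two corrections. The horizontal correction is the inverse of the product of the horizontal factors, taken in their order of appearance. The vertical correction is defined in the same way. They are supported in $\mathcal W$ and $\mathcal V$. They are the identity on $[-50,50]^2$, because the profiles of each kind add up to zero.

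We claim that the new word equals the factor of $P$ at $z_\nu$. On $[-20,20]^2$ this is clear, since each step moves a point by at most 1. Let $z\in\mathcal W$ lie outside this square. Its images under the partial products of the horizontal factors stay in $\mathcal W$. They avoid $[-1,1]^2$, whose preimages under these partial products lie in $[-9,9]^2$. So they avoid $\mathcal V$, and the vertical factors never act. The horizontal factors, with their correction, then return $z$ to itself. The case $z\in\mathcal V$ is symmetric, and all other points are fixed by every factor. This proves the claim.

Inserting identities, we obtain twenty factors, horizontal for odd $\iota$ and vertical for even $\iota$. The horizontal ones are negligible, and the vertical ones become negligible after conjugation by $A$. For different $\nu$ the supports are disjoint, so we can multiply over $\nu$. ∎

### 3.4. The conjugacies $H_n$

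We put $H_{n_0}=\mathrm{id}$ and
$$H_{n+1}=H_n\,B_n\,X\,Y^{-1}h,$$
where $h$, $Y$ and $X$ are constructed in three steps.

**Step 1: placing the switching levels.** We first build a map $c$ of $Q$ that squeezes a thin strip around $t=\frac12$. In this paragraph $t$ is measured from $\frac12$. Choose a diffeomorphism $\vartheta$ of $[0,1]$ such that:

- $\vartheta$ is the identity within $1/(2b)$ of the endpoints;
- $\vartheta(y)=\frac12+(y-\frac12)/\lambda$ on $[1/b,1-1/b]$;
- $1/\lambda\le\vartheta'\le Cb$.

Choose a smooth function $\omega$ supported in $\{|t|\le C'/b\}$, with $\omega(t)=t$ for $|t|\le2b^{-2}$ and $-1/(2Cb)\le\omega'\le1$. Both functions can be chosen with derivatives of each order polynomially bounded in $b$. The maps
$$c_1(t,y)=\big(t+\omega(t)(\vartheta'(y)-1),\ y\big),\qquad c_2(t,y)=\big(t,\ y+\omega'(t)(\vartheta(y)-y)\big)$$
have the same Jacobian $1+\omega'(t)(\vartheta'(y)-1)\ge1/\lambda$. They are diffeomorphisms, being increasing in the variable that they change. So $c=c_2c_1^{-1}$ preserves area, $L_r(c)=O(\log b)$, and the support of $c$ has area $O(1/b)$. Moreover
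$$c(t,y)=(\lambda t,\vartheta(y))\qquad\text{for }|t|\le2b^{-6},\quad y\in[1/b,1-1/b].$$

Next choose a smooth function $\tau:[0,1]\to[0,1]$, with $C^r$ norm $O(b^r)$, that vanishes within $1/b$ of $0$, $\frac12$ and $1$. We require $\tau(y)=s_n(y)\alpha_{n+1}$ mod 1, except within $2/b$ of these three points and of the jumps of $s_n$. The exceptional set has length $O(R_{n+1}/b)=O(1/k)$. If $s_n=0$ we take $\tau=0$. Put
$$h=W_\tau\circ[c],$$
where $[c]$ acts by $c$ on every level. The map $h$ is moderate and commutes with $S_{\alpha_n}$.

The switching time $\nu N_{n+1}$ equals $J_n(a/2+\nu a/b^7)$ modulo $q_{n+1}$. By (2), for $(u,y)\in Q_{n+1}$,
$$h\,\kappa^{n+1}_{\nu N_{n+1}}(u,y)=\kappa_0\Big(z_\nu+\big(\lambda\rho u/a,\ (y-\tfrac12)/\lambda\big)\Big).$$
The map $B_{n+1}S_{\alpha_{n+1}}B_{n+1}^{-1}$ is $S_{\alpha_{n+1}}$ followed by the gates $O_{n+1,\nu}$, each acting on its switching level. Therefore
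$$h\,B_{n+1}S_{\alpha_{n+1}}B_{n+1}^{-1}\,h^{-1}=\hat P\circ hS_{\alpha_{n+1}}h^{-1},\tag{11}$$
where $\hat P$ acts by $P$ on the level 0 of the $n$-th tower and is the identity elsewhere.

**Step 2: keeping the change of angle away from $B_n$.** The flow $\tilde S_t=hS_th^{-1}$ commutes with $S_{\alpha_n}$. It is Hamiltonian, with Hamiltonian $y\circ h^{-1}$ of $C^r$ norm $a^{o(1)}$.

On each level, multiply this Hamiltonian by a cutoff function equal to 1 on $\kappa_j([\eta_n/2,1-\eta_n/2]^2)$ and supported in $\kappa_j([\eta_n/4,1-\eta_n/4]^2)$. On the level $j$, for $0\le j<q$, let $Y$ be the time-$j\varepsilon$ map of the resulting flow. Elsewhere let $Y$ be the identity. Since $j\varepsilon<1/a$, the map $Y$ is negligible. It is the identity on the level 0, and
$$Y=\tilde S_{j\varepsilon}\quad\text{on }\kappa_j(Q_n).\tag{12}$$

Put
$$S'=Y^{-1}hS_{\alpha_{n+1}}h^{-1}Y=Y^{-1}S_{\alpha_n}\tilde S_\varepsilon Y.$$
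By (12), $S'\kappa_j=\kappa_{j+1}$ on $Q_n$ for $0\le j\le q-2$. So $Z=S_{\alpha_n}^{-1}S'$ is negligible and is the identity on $\kappa_j(Q_n)$ for these $j$. As $B_{n,q-1}=\mathrm{id}$, these sets contain the support of $B_n$. Hence $Z$ commutes with $B_n$, and
$$B_nS'B_n^{-1}=B_nS_{\alpha_n}B_n^{-1}\circ Z.\tag{13}$$

**Step 3: moving the shears along the tower.** Put $j_0=0$. Let
$$X_j=(P_{20}\cdots P_{\iota+1})^{-1}\ \text{ for }j_\iota\le j<j_{\iota+1},\ 0\le\iota<20,\qquad X_j=\mathrm{id}\ \text{ for }j_{20}\le j<q,$$
and $X=[X_j]$. Since $X_{q-1}=\mathrm{id}$, Step 2 gives $S'X^{-1}S'^{-1}=[X_{j-1}^{-1}]$. Now $X_0P=\mathrm{id}$. For $1\le j<q$, the map $X_jX_{j-1}^{-1}$ equals $P_\iota$ if $j=j_\iota$, and it is the identity otherwise. Therefore
$$X\,\hat PS'\,X^{-1}=\check P\,S',\tag{14}$$
where $\check P$ acts by $P_\iota$ on the level $j_\iota$, $1\le\iota\le20$, and is the identity elsewhere. By Lemma 3.3, $B_n\check PB_n^{-1}$ is negligible.

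The map $Y$ commutes with $\hat P$. Combining (11), (14) and (13), we obtain the main identity
$$T_{n+1}=\big(H_nB_n\check PB_n^{-1}H_n^{-1}\big)\circ T_n\circ\big(H_nZH_n^{-1}\big).\tag{15}$$

**Verification of properties 2, 4 and 5.** By Lemma 3.3 and (10), $L_r(X)\le k_{n+1}^{o(1)}$. Hence $L_r(H_{n+1})\le L_r(H_n)+k_{n+1}^{o(1)}$, and so $L_r(H_n)\le k_n^{o(1)}$. Thus $H_n$ is moderate, which gives property 2. Property 5 is clear from the construction.

For property 4, let $w=\kappa^{n+1}_J(u,y)$. Outside a set of area $O(1/k)$, the following conditions hold:

- $\tau(y)=s_n(y)\alpha_{n+1}$ mod 1;
- $J+s_n(y)=J_n(i)+j$, where $j$ is a bulk index;
- $w$ is at distance more than $1/q_{n+1}$ from the support of $[c]$;
- with $t=(i+\rho u)/a$, we have $(t,y)\in Q_n$ and $\tilde\Phi_n(t,y)=\Phi_n(t,y)$.

By (2), $W_\tau w=S_{j\varepsilon}\kappa_j(t,y)$. The map $[c]$ fixes $S_{-j\varepsilon}w$, so $hS_{-j\varepsilon}w=\kappa_j(t,y)$. By (12),
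$$hw=\tilde S_{j\varepsilon}\kappa_j(t,y)=Y\kappa_j(t,y).$$
On a bulk level, $X_j=\mathrm{id}$ and $B_{n,j}=\tilde\Phi_n$. Hence $H_{n+1}w=H_n\kappa_j(\Phi_n(t,y))$, as required.

### 3.5. Convergence, and proof that the limit is a pseudo-rotation

Since $H_n$ is moderate, the two outer factors in (15) are negligible. Their $C^r$ distances to the identity are therefore summable, for every $r$. It follows that $T_n^{\pm1}$ is bounded in every $C^r$, and that $T_n$ converges to an area-preserving diffeomorphism $T$ with
$$d_r(T,T_n)\le a_n^{-1+o(1)}.$$
The maps $H_n$ and $B_n$ are the identity within $\eta_n/4$ of $\partial\mathbb A$. There $T_n=S_{\alpha_n}$, so $T$ has the jet of $S_\alpha$ along the boundary.

Put $H_n'=H_nB_nY^{-1}h$. By (13),
$$H_n'S_\alpha H_n'^{-1}=\big(H_n'S_{\alpha-\alpha_{n+1}}H_n'^{-1}\big)\circ T_n\circ\big(H_nZH_n^{-1}\big).\tag{16}$$
The first factor is negligible at stage $n+1$, because $L_r(H_n')=o(k_{n+1})$ and $\alpha-\alpha_{n+1}\le2/a_{n+1}$. So the left-hand side tends to $T$, and $T\in\bar{\mathcal A}_\alpha$.

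Finally, $B_n$ moves points horizontally by at most $1/q_n$, and $H_n^{-1}TH_n$ is uniformly within $a_n^{-1+o(1)}$ of $B_nS_{\alpha_n}B_n^{-1}$. So, for large $n$, the natural lift of $H_n^{-1}TH_n$ advances every point by an amount within $3/q_n$ of $\alpha_n$. The lift of $H_n$ moves points by a bounded amount. Therefore the rotation set of $T$ lies within $3/q_n$ of $\alpha_n$ for all large $n$, and it equals $\{\alpha\}$.

This proves property 1. Proposition 1.4 is proved, and so is Theorem 1.1 on $\mathbb A$.

### 3.6. Extension to the other surfaces

Let $M$ be as in Theorem 1.1. By the slice theorem, there is an equivariant map $\Gamma:\mathbb A\to M$ that carries Lebesgue measure to $\mu$ and sends the interior of $\mathbb A$ diffeomorphically onto an open set of full measure. Near each boundary circle, $\Gamma$ is either a local diffeomorphism or, in a suitable chart, a polar map. For the disc, $\Gamma(x,y)=\sqrt y\,e^{2\pi ix}$. In all cases, at distance at least $\eta$ from $\partial\mathbb A$, the derivatives of $\Gamma^{\pm1}$ of each order are bounded by a power of $1/\eta$.

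All our conjugacies are the identity near $\partial\mathbb A$, so they descend to $M$. Each outer factor in (15) and (16) is a negligible rotation composed with a negligible map that is the identity within $\eta_{n+1}/4$ of $\partial\mathbb A$. Since $\eta_{n+1}=a_n^{-o(1)}$, these factors remain negligible on $M$.

Hence the maps induced by $T_n$ converge in $C^\infty(M)$ to an element of $\bar{\mathcal A}_\alpha$, with the jet of $S_\alpha$ along $\partial M$. The map $\Gamma$ is a metric isomorphism between $T$ and this limit. On the disc and on the sphere, the limit fixes the centers of rotation, and by §3.5 all other points turn with rotation number $\alpha$. This completes the proof of Theorem 1.1, and Corollary 1.2 follows. ∎
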